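\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\T}{\mathbf T}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Nonamenable groups and the solutions\\ of Yuzvinskii's addition formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\em ABSTRACT:}
Over a nonamenable group $\Gamma$, every invariant of linear subshifts, or of expansive actions on compact Abelian groups, that satisfies Yuzvinskii's addition formula is identically zero. No positivity or normalization is assumed, and the values may lie in any Abelian group. We also determine all such invariants of expansive actions on arbitrary compact metrizable groups. The same method shows that the $G$-theory of $R\Gamma$ vanishes for every ring $R$. This proves a conjecture of L\"uck and answers a question of L\"uck and Reich.

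\medskip
\noindent{\em 2020 AMS CLASSIFICATION NUMBERS:} 22D40, 37B40, 43A07, 16S34, 19A31

\section{Introduction}
{\bf The addition formula for amenable groups} \cite{Y},\cite{LSW},\cite{Li}

\medskip\noindent
{\em Let a countable amenable group act by continuous automorphisms on a compact metrizable group $X$. For every closed, invariant, normal subgroup $K$, topological entropy satisfies}
$$h(X)=h(K)+h(X/K).$$

\medskip\noindent
This was proved for $\Z$ by Yuzvinskii, for $\Z^d$ by Lind, Schmidt and Ward, and in general by Li. An example of Ornstein and Weiss \cite{OW} showed that free groups behave differently. Elek \cite{E1} proposed six axioms for an entropy of linear subshifts, the addition formula among them. He proved that they are contradictory when the acting group has a finite classifying space with nonzero Euler characteristic. For sofic entropy, Hayes \cite{H} and Gaboriau and Seward \cite{GS} derived failures of the formula from $\ell^2$-invariants.

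The most general obstruction so far comes from a theorem of Bartholdi \cite{B}. As observed in \cite{GS}, it gives, over every nonamenable group, a linear map from a full shift onto a full shift with a larger alphabet. The addition formula then forces the kernel to have negative entropy. This rules out nonnegative invariants, but it says nothing against invariants that may be negative. Such invariants occur naturally: Bowen's $f$-invariant satisfies the addition formula for a large class of actions of free groups \cite{BG}.

In this paper we treat the addition formula as a functional equation, with no other axiom, and find all its solutions for every countable nonamenable group. On linear subshifts, and on expansive actions on compact Abelian groups, the only solution is zero. On expansive actions on general compact groups, the solutions are the weighted counts of non-Abelian simple factors. In module-theoretic form, the argument settles L\"uck's conjecture on amenability and $G$-theory.

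\section{The addition axiom for actions on compact groups}
Let $\Gamma$ be a countable group. A {\em $\Gamma$-group} is a compact metrizable group on which $\Gamma$ acts by continuous automorphisms. A {\em morphism} is a continuous equivariant homomorphism, and a {\em $\Gamma$-subgroup} is a closed invariant subgroup. For a compact metrizable group $A$, the full shift $\Sigma(\Gamma,A)$ is the group $A^\Gamma$ with the action $(\gamma\tau)(g)=\tau(g\gamma)$. We write $\Z_m=\Z/m\Z$, $\T=\R/\Z$ and $\N=\{0,1,2,\dots\}$.

A {\em group subshift} is a $\Gamma$-group isomorphic to a $\Gamma$-subgroup of $\Sigma(\Gamma,A)$ with $A$ finite. It is a {\em linear subshift} if $A$ can be chosen Abelian. All coordinate projections of a $\Gamma$-subgroup of $\Sigma(\Gamma,A)$ have the same image, so every Abelian group subshift is linear. A $\Gamma$-group is {\em expansive} if some neighbourhood of the identity contains no orbit other than that of the identity. Group subshifts are expansive.

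Throughout, $\cC$ denotes one of four classes: linear subshifts, group subshifts, expansive Abelian $\Gamma$-groups, or all expansive $\Gamma$-groups. Each is closed under finite products and passage to $\Gamma$-subgroups. A function $h$ from $\cC$ to an Abelian group $\Lambda$ is {\em additive} if it satisfies the following axiom.

\medskip\noindent
(Y)\quad For every surjective morphism $T:X\to X'$ with $X,X'\in\cC$,
$$h(X)=h(\Ker T)+h(X').$$

\noindent
It follows that $h$ vanishes on the trivial group and takes equal values on isomorphic $\Gamma$-groups. For linear subshifts, (Y) is axiom (A6) of \cite{E1}. The other five axioms there ask that $h$ be real valued, equal to $\log_2|A|$ on $\Sigma(\Gamma,A)$, nonnegative and monotone, invariant under topological conjugacy, and zero on finite subshifts. We assume none of them.

We start with two elementary propositions, valid for every $\Gamma$. The first combines the Eilenberg swindle with the fibre product familiar from Schanuel's lemma. The infinite power that appears in it need not belong to $\cC$.

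\begin{prop}\label{swindle}
Let $X\in\cC$, and let $\Gamma$ act diagonally on $X^{\N}$. If there is a surjective morphism $P:Z\to X^{\N}$ with $Z\in\cC$, then $h(X)=0$ for every additive function $h$ on $\cC$.
\end{prop}
\begin{proof}
Write $P=(P_0,P_1,P_2,\dots)$ and put $P'=(P_1,P_2,\dots)$. This is another surjective morphism $Z\to X^{\N}$. The groups $\Ker P$, $\Ker P'$ and
$$W=\{(z,z')\in Z\times Z:\ P(z)=P'(z')\}$$
belong to $\cC$. Both projections $W\to Z$ are surjective, and their kernels are isomorphic to $\Ker P'$ and $\Ker P$ respectively. Hence
$$h(\Ker P')=h(W)-h(Z)=h(\Ker P).$$
On the other hand, $P_0$ maps $\Ker P'$ onto $X$ with kernel $\Ker P$. So $h(\Ker P')=h(\Ker P)+h(X)$, and $h(X)=0$.
\end{proof}

The second proposition supplies additive functions. Call a $\Gamma$-group {\em simple} if it is non-Abelian and has no normal $\Gamma$-subgroup other than itself and the trivial one. A {\em good series} for $X$ is a finite chain of $\Gamma$-subgroups
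$$X=X_0\supseteq X_1\supseteq\dots\supseteq X_l=1,$$
each normal in its predecessor, whose factors $X_i/X_{i+1}$ are Abelian or simple. For a simple $Y$, let $m_Y(X)$ be the number of factors isomorphic to $Y$.

\begin{prop}\label{mult}
The number $m_Y(X)$ does not depend on the good series. If $T:X\to X'$ is a surjective morphism and both $\Ker T$ and $X'$ have good series, then so does $X$, and
$$m_Y(X)=m_Y(\Ker T)+m_Y(X').$$
\end{prop}
\begin{proof}
Let $(X_i)$ and $(Z_j)$ be good series for $X$. As in Schreier's refinement theorem, insert the groups $X_{i+1}(X_i\cap Z_j)$ in the first and the groups $Z_{j+1}(X_i\cap Z_j)$ in the second. These are compact and invariant. By the Zassenhaus lemma, the $(i,j)$-th factors of the two refinements are quotients of $X_i\cap Z_j$ by the same kernel. The quotient maps are morphisms, so by compactness these factors are isomorphic $\Gamma$-groups. Refining replaces an Abelian factor by Abelian factors, and a simple factor by itself and some trivial factors. This proves the first claim.

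For the second, pull a good series of $X'$ back to $X$ and continue it with a good series of $\Ker T$.
\end{proof}

\section{Nonamenable groups}
By F\o lner's criterion, a group $\Gamma$ is nonamenable if and only if there are a finite set $S_0\subset\Gamma$ and a number $\lambda>1$ such that
\begin{equation}\label{folner}
|S_0F|\ge\lambda|F|\qquad\text{for every finite }F\subset\Gamma.
\end{equation}
This is the only property of $\Gamma$ that our constructions use. Our main result is the following.

\begin{theo}\label{main}
For a countable group $\Gamma$ the following are equivalent.
\begin{itemize}
\item[(a)] $\Gamma$ is nonamenable.
\item[(b)] Every additive function on linear subshifts, with values in any Abelian group, is identically zero.
\item[(c)] Every additive function on expansive Abelian $\Gamma$-groups, with values in any Abelian group, is identically zero.
\item[(d)] Every Abelian $\Gamma$-group is the image of an expansive Abelian $\Gamma$-group under a morphism.
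\end{itemize}
\end{theo}

Without commutativity the addition formula does have nonzero solutions, and they can be listed.

\begin{theo}\label{class}
Let $\Gamma$ be countable and nonamenable, and let $\cC$ be the class of group subshifts or the class of all expansive $\Gamma$-groups. Every member of $\cC$ has a good series, and the additive functions $h:\cC\to\Lambda$ are exactly the functions
$$h(X)=\sum_Y m_Y(X)\,c_Y.$$
Here $Y$ runs over the isomorphism classes of simple group subshifts, and the elements $c_Y\in\Lambda$ are arbitrary.
\end{theo}

The proof shows that the simple group subshifts are, up to isomorphism, the $\Gamma$-subgroups of $\Sigma(\Gamma,A)$ with surjective coordinate projections, where $A$ is a finite non-Abelian simple group. In particular, for a finite group $A$, all additive functions vanish on $\Sigma(\Gamma,A)$ if and only if $A$ is solvable.

Our third theorem is algebraic. Rings are associative and unital. Following L\"uck, let $G_0(R\Gamma)$ be the Abelian group generated by the classes of all finitely generated $R\Gamma$-modules, with a relation $[M]=[M']+[M'']$ for every exact sequence $0\to M'\to M\to M''\to0$ of such modules. More generally, let $G_i(R\Gamma)$ be the $i$-th Quillen $K$-group of this exact category.

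\begin{theo}\label{gth}
If $\Gamma$ is a nonamenable group, not necessarily countable, and $R$ is any ring, then $G_i(R\Gamma)=0$ for all $i\ge0$.
\end{theo}

Let us compare these statements with earlier work. Elek's argument \cite{E1} does not use positivity, but it needs a nonzero Euler characteristic and prescribed values on full shifts and on finite subshifts. The argument from \cite{B} and \cite{GS} covers all nonamenable groups, but it needs positivity. Theorem \ref{main}(b) needs none of these hypotheses. Part (d) is an algebraic counterpart of Seward's theorem \cite{Se} that every action of a nonamenable group is a factor of a small action.

Part (b) cannot be restricted to subshifts of finite type, that is, to those whose dual module $M$ is finitely presented. Indeed, let $\Gamma$ be free of finite rank. For such $M$ the groups $H_0(\Gamma,M)$ and $H_1(\Gamma,M)$ are finite and the higher homology vanishes. So $\log_2|H_0(\Gamma,M)|-\log_2|H_1(\Gamma,M)|$ is additive on exact sequences of such subshifts, and it equals $\log_2|A|$ on $\Sigma(\Gamma,A)$. The subshifts in the two arguments just mentioned are all of finite type.

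L\"uck \cite{L1} proved that $[\C\Gamma]\in G_0(\C\Gamma)$ has infinite order if $\Gamma$ is amenable, and is zero if $\Gamma$ contains a free group of rank two. He conjectured that the nonvanishing of $[R\Gamma]$ characterizes amenability \cite[Conjecture 7.13]{L2}. For a commutative domain $R$ the amenable half is known, since $[R\Gamma]$ is detected by the mean dimension over the field of fractions \cite{E2},\cite{LL}. Theorem \ref{gth} gives the other half. It also answers the stronger question of L\"uck and Reich \cite[\S3.1.2]{LR}, whether $G_0(\C\Gamma)=0$ for all nonamenable $\Gamma$. They record this as unknown even for $\Z*\Z$. That the Grothendieck group of finitely generated modules can vanish for a non-Noetherian ring goes back to a commutative example of Swan; see the exercises to \cite[\S II.7]{W}.

\section{The Proof of Theorem \ref{main}}
Let $R$ be a ring. We regard $(R\Gamma)^n$ as the right $R\Gamma$-module of finitely supported functions $\Gamma\to R^n$. Matrices over $\Z\Gamma$ act on it from the left by module homomorphisms, with $(sf)(g)=f(s^{-1}g)$ for $s\in\Gamma$.

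The next proposition is an integral form of Bartholdi's theorem \cite{B}. He worked over fields, and Kropholler and Lorensen \cite{KL} extended his result to domains. The set system and the averaging in the proof are Bartholdi's. We replace his generic matrices by Vandermonde matrices built from cyclotomic units, so that one matrix serves for all rings.

\begin{prop}\label{matrix}
Let $\Gamma$ be a nonamenable group. There are $n\ge1$ and $a,b\in M_n(\Z\Gamma)$ such that for every ring $R$ the map
$$(R\Gamma)^n\oplus(R\Gamma)^n\to(R\Gamma)^n,\qquad (f,f')\mapsto af+bf',$$
is injective.
\end{prop}
\begin{proof}
Take $S_0$ and $\lambda$ as in (\ref{folner}). Put $S=S_0^t$, $r=|S|$ and $\eta=1+\frac12+\dots+\frac1r$. Since $\eta\le1+t\ln|S_0|$, we can fix $t$ with $\lambda^t\ge2\eta$. Then
\begin{equation}\label{expand}
|SF|\ge2\eta|F|\qquad\text{for every finite }F\subset\Gamma.
\end{equation}

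Form a list $B_1,\dots,B_N$ in which each nonempty subset $B$ of $S$ occurs exactly $(|B|-1)!\,(r-|B|)!$ times. Its length is
$$N=\sum_{j=1}^r\binom rj(j-1)!\,(r-j)!=r!\,\eta.$$
For every nonempty $D\subseteq S$ we have
\begin{equation}\label{count}
|\{i:\ |B_i\cap D|=1\}|=r!.
\end{equation}
To see this, assign to each linear ordering of $S$ the initial segment ending at the first element of $D$. This segment meets $D$ in one point, and each $B$ with $|B\cap D|=1$ arises from exactly $(|B|-1)!\,(r-|B|)!$ orderings.

Choose a prime $q>rN$ and a primitive $q$-th root of unity $\zeta$. Let $\mathcal O=\Z[\zeta]$ and $\omega_l=(\zeta^l-1)/(\zeta-1)\in\mathcal O$ for $0<l<q$. Each $\omega_l$ is a unit, since $\zeta$ is a power of $\zeta^l$ and so $(\zeta-1)/(\zeta^l-1)\in\mathcal O$. Hence $\omega_l-\omega_{l'}=\zeta^{l'}\omega_{l-l'}$ is a unit for $l>l'$. Assign distinct members $\omega(i,s)$ of this family to the pairs $(i,s)\in\{1,\dots,N\}\times S$.

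Let $V=\mathcal O\otimes_{\Z}R$. For a finitely supported function $f=(f_0,\dots,f_{2N-1})$ from $\Gamma$ to $V^{2N}$, define $\Theta f:\Gamma\to V^N$ by
$$(\Theta f)_i(g)=\sum_{s\in B_i}\ \sum_{j=0}^{2N-1}\omega(i,s)^jf_j(s^{-1}g)\qquad(1\le i\le N).$$
A $\Z$-basis of $\mathcal O$ identifies $V$ with $R^{q-1}$. With $n=N(q-1)$, the map $\Theta$ becomes left multiplication by an $n\times2n$ matrix $(a\ \ b)$ over $\Z\Gamma$ which does not depend on $R$. We must show that $\Theta$ is injective.

Let $f\ne0$ have support $F$. For $g\in SF$ the set $D_g=\{s\in S:s^{-1}g\in F\}$ is nonempty. Call a triple $(x,i,s)\in F\times\{1,\dots,N\}\times S$ {\em exposed} if $B_i\cap D_{sx}=\{s\}$. For fixed $g\in SF$, the exposed triples with $sx=g$ correspond bijectively to the indices $i$ with $|B_i\cap D_g|=1$. By (\ref{count}) and (\ref{expand}), the number of exposed triples is
$$r!\,|SF|\ge2N|F|.$$
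So there are $x\in F$ and $2N$ distinct pairs $(i,s)$ for which $(x,i,s)$ is exposed. For each of these pairs, $s$ is the only element of $B_i$ that contributes to $(\Theta f)_i(sx)$, and thus
$$(\Theta f)_i(sx)=\sum_{j=0}^{2N-1}\omega(i,s)^jf_j(x).$$
The coefficients of these $2N$ equations form a Vandermonde matrix whose determinant is a unit of $\mathcal O$. This matrix acts invertibly on $V^{2N}$. As $f(x)\ne0$, we get $\Theta f\ne0$.
\end{proof}

Our $n$ is very large. Whether $n=1$ suffices for $R=\Z$ is part of \cite[Conjecture 0.1]{KL}, which we neither use nor settle. In the next two propositions $\Gamma$ is nonamenable and $n,a,b$ are as above.

\begin{prop}\label{embed}
Let $R$ be a ring and let $E$ be a right $R\Gamma$-module containing a copy of $(R\Gamma)^n$. Then every countably generated right $R\Gamma$-module embeds in a quotient of $E$.
\end{prop}
\begin{proof}
Consider the homomorphism
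$$\bigoplus_{i\in\N}(R\Gamma)^n\to(R\Gamma)^n,\qquad(f_i)\mapsto\sum_{i\ge0}b^iaf_i=af_0+b\Big(\sum_{i\ge1}b^{i-1}af_i\Big).$$
If the image of $(f_i)$ is zero, then by Proposition \ref{matrix} both $f_0$ and the sum in parentheses vanish. Repeating the argument gives $f_i=0$ for all $i$. So $E$ contains a free submodule $L$ with a countably infinite basis. Every countably generated module is isomorphic to $L/L'$ for some submodule $L'$, and $L/L'\subseteq E/L'$.
\end{proof}

Now let $\Gamma$ be countable. Pontryagin duality $X\mapsto\widehat X$, with $(\chi\gamma)(x)=\chi(\gamma x)$, is an anti-equivalence between Abelian $\Gamma$-groups and countable right $\Z\Gamma$-modules. It exchanges injections and surjections. The pairing $\langle f,\tau\rangle=\sum_gf(g)\cdot\tau(g)$ identifies $(\Z\Gamma)^n$ with the dual of $\Sigma(\Gamma,\T^n)$. Likewise $(\Z_m\Gamma)^n$ is the dual of $\Sigma(\Gamma,\Z_m^n)$.

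\begin{prop}\label{exp}
There is a countable right $\Z\Gamma$-module $E$ which contains a copy of $(\Z\Gamma)^n$ and whose dual is expansive.
\end{prop}
\begin{proof}
Write $a=\sum_sa_ss$ with $a_s\in M_n(\Z)$. Let $k\ge1$ be the sum of the absolute values of all entries of all the $a_s$. Put
$$c=2kI+a,\qquad E=(\Z\Gamma)^n/c(\Z\Gamma)^n.$$
Suppose that $cf+bf'=0$ with $f,f'\in(\Z\Gamma)^n$ not both zero. After dividing by a power of $2$, we may assume that $(f,f')$ is nonzero modulo $2$. Since $c\equiv a$ modulo $2$, this contradicts Proposition \ref{matrix} for $R=\Z_2$. Hence $f'\mapsto bf'$ induces an embedding $(\Z\Gamma)^n\to E$.

Expansiveness follows by the usual argument for a dominant diagonal. The dual of $E$ is
$$\widehat E=\{\tau\in\Sigma(\Gamma,\T^n):\ 2k\tau+a^*\tau=0\},\qquad(a^*\tau)(g)=\sum_sa_s^{\top}\tau(sg).$$
The same formula defines $a^*$ on bounded functions $u:\Gamma\to\R^n$, and $\|a^*u\|_\infty\le k\|u\|_\infty$. Let $U$ be the set of $\tau\in\widehat E$ whose value at the identity of $\Gamma$ has all coordinates within $1/(4k)$ of zero. If the orbit of $\tau$ lies in $U$, then $\tau$ lifts to a function $u:\Gamma\to\R^n$ with $\|u\|_\infty\le1/(4k)$. The function $2ku+a^*u$ takes values in $\Z^n$ and has norm at most $3/4$, so it is zero. Thus $2k\|u\|_\infty\le k\|u\|_\infty$, and $\tau=0$.
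\end{proof}

We can now prove Theorem \ref{main}. Assume (a), and let $X$ be an Abelian $\Gamma$-group. By Proposition \ref{embed}, $\widehat X$ embeds in a quotient of the module $E$ of Proposition \ref{exp}. Dually, a $\Gamma$-subgroup of $\widehat E$ maps onto $X$. That subgroup is expansive, so (d) holds.

If $X$ is expansive and Abelian, apply (d) to $X^{\N}$. Proposition \ref{swindle} then shows that every additive function vanishes on $X$. This is (c).

If $X$ is a linear subshift, then $X^{\N}$ is annihilated by some integer $m\ge2$, so its dual is a countable $\Z_m\Gamma$-module. By Proposition \ref{embed} this module embeds in a quotient of $(\Z_m\Gamma)^n$. Dually, a $\Gamma$-subgroup of $\Sigma(\Gamma,\Z_m^n)$ maps onto $X^{\N}$. Proposition \ref{swindle} gives (b).

Conversely, let $\Gamma$ be amenable. Topological entropy is finite on expansive actions, satisfies (Y) by Li's theorem quoted in the Introduction, and is positive on $\Sigma(\Gamma,\Z_2)$. So (b) and (c) fail. Entropy does not increase under surjective morphisms and is infinite on $\Sigma(\Gamma,\T)$, so (d) fails too.\qed

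\section{The Proof of Theorem \ref{class}}
In the next two propositions $\Gamma$ is any countable group. The first is a version of a standard fact about subdirect products.

\begin{prop}\label{simple}
Let $A$ be a finite non-Abelian simple group, and let $X$ be a $\Gamma$-subgroup of $\Sigma(\Gamma,A)$ whose coordinate projections $\pi_g:X\to A$ are surjective. Then $X$ is simple.
\end{prop}
\begin{proof}
Clearly $X$ is non-Abelian. Let $K$ be a nontrivial normal $\Gamma$-subgroup. The group $\pi_g(K)$ is normal in $A$ and independent of $g$. It is therefore nontrivial, and equals $A$.

For finite $F\subset\Gamma$ put $X_F=\bigcap_{g\in F}\Ker\pi_g$, with $X_\emptyset=X$. We claim that
$$X_F\subseteq KX_{F\cup\{g\}}\qquad\text{for all }g\in\Gamma.$$
The group $\pi_g(X_F)$ is normal in $A$. If it is trivial, then $X_F=X_{F\cup\{g\}}$. Otherwise it equals $A$, and $\pi_g$ maps $[K,X_F]\subseteq K\cap X_F$ onto $[A,A]=A$. In that case $X_F=(K\cap X_F)X_{F\cup\{g\}}$. This proves the claim.

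By induction, $X=KX_F$ for every finite $F$. The groups $X_F$ form a neighbourhood base of the identity, so $K$ is dense. Since $K$ is closed, $K=X$.
\end{proof}

\begin{prop}\label{series}
Every group subshift has a good series whose factors are linear subshifts or groups as in Proposition \ref{simple}. Every expansive $\Gamma$-group has a good series whose factors are expansive Abelian $\Gamma$-groups or groups as in Proposition \ref{simple}.
\end{prop}
\begin{proof}
Let $X\subseteq\Sigma(\Gamma,A)$ with $A$ finite. We use induction on $|A|$, and may assume that the coordinate projections are surjective. If $A$ is Abelian or simple, the series $X\supseteq1$ will do. Otherwise let $B$ be a proper nontrivial normal subgroup of $A$. The natural morphism $X\to\Sigma(\Gamma,A/B)$ has its kernel inside $\Sigma(\Gamma,B)$. The induction hypothesis applies to its image and its kernel, and we join their series as in Proposition \ref{mult}.

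Now let $X$ be expansive, and let $U$ be a neighbourhood of the identity containing no nontrivial orbit. By the Peter--Weyl theorem there is a continuous homomorphism $\pi$ of $X$ onto a compact Lie group $L$ with $\Ker\pi\subseteq U$. Sending $x$ to the function $g\mapsto\pi(gx)$ embeds $X$ as a $\Gamma$-subgroup of $\Sigma(\Gamma,L)$.

By a theorem of Lam \cite{La} (see also \cite[\S2]{Sch}), a compact connected group with an expansive action by automorphisms is Abelian. Hence the identity component $X^0$ is Abelian, and so is the identity component $L^0=\pi(X^0)$ of $L$. The kernel of the natural morphism $X\to\Sigma(\Gamma,L/L^0)$ lies in $\Sigma(\Gamma,L^0)$, so it is Abelian. It is expansive because $X$ is. The image of this morphism is a group subshift, to which the first part applies.
\end{proof}

Let $\Gamma$ and $\cC$ be as in Theorem \ref{class}, and let $h$ be additive on $\cC$. Given $X\in\cC$, take the series $(X_i)$ of Proposition \ref{series}. Its terms and its factors lie in $\cC$, so
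$$h(X)=\sum_ih(X_i/X_{i+1}).$$
The restriction of $h$ to the Abelian members of $\cC$ is additive, and so it vanishes by Theorem \ref{main}. What remains is $h(X)=\sum_Ym_Y(X)h(Y)$. Conversely, by Propositions \ref{series} and \ref{mult}, each $m_Y$ is defined and additive on $\cC$. For a given $X$ only finitely many $m_Y(X)$ are nonzero. So every choice of the $c_Y$ gives an additive function.\qed

\section{The Proof of Theorem \ref{gth}}
We work with right modules. The case of left modules follows, since $(R\Gamma)^{\rm op}\cong R^{\rm op}\Gamma$. Propositions \ref{matrix} and \ref{embed} did not use the countability of $\Gamma$. Taking $E=(R\Gamma)^n$ in the latter, we obtain:

\medskip\noindent
$(*)$\quad Every countably generated $R\Gamma$-module embeds in a finitely generated one.

\medskip
For $G_0$ it is enough to dualize Proposition \ref{swindle}. Let $M$ be finitely generated, and let $M^{(\N)}$ be the direct sum of countably many copies of $M$. By $(*)$ there is an embedding $j:M^{(\N)}\to Q$ with $Q$ finitely generated. Define a second embedding by $j'(u_0,u_1,\dots)=j(0,u_0,u_1,\dots)$, and put
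$$W=(Q\oplus Q)/\{(j(u),-j'(u)):u\in M^{(\N)}\}.$$
Since $j$ and $j'$ are injective, both copies of $Q$ embed in $W$. We obtain exact sequences of finitely generated modules
\begin{gather*}
0\to Q\to W\to Q/\im j'\to0,\qquad 0\to Q\to W\to Q/\im j\to0,\\
0\to M\to Q/\im j'\to Q/\im j\to0.
\end{gather*}
The first two give $[Q/\im j']=[Q/\im j]$, and the third then gives $[M]=0$. Hence $G_0(R\Gamma)=0$.

For general $i$ we use Quillen's resolution theorem \cite[\S4, Theorem 3]{Q}. An exact category and its opposite have the same $K$-groups, so we may state it in dual form. Let $\mathcal P$ be a full, extension-closed subcategory of an essentially small exact category $\mathcal M$. Suppose that
\begin{itemize}
\item[(i)] whenever $0\to M'\to P\to M''\to0$ is exact in $\mathcal M$ and $P\in\mathcal P$, we have $M''\in\mathcal P$;
\item[(ii)] every $M'\in\mathcal M$ is the first term of such a sequence.
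\end{itemize}
Then $K_i(\mathcal P)\cong K_i(\mathcal M)$ for all $i\ge0$.

Let $\mathcal M$ consist of the countably generated and $\mathcal P$ of the finitely generated $R\Gamma$-modules. Both are essentially small and closed under extensions in the category of all modules. Condition (i) is clear, and (ii) follows from $(*)$. So $G_i(R\Gamma)\cong K_i(\mathcal M)$.

It remains to apply the Eilenberg swindle. The functor $\Phi(M)=M^{(\N)}$ is exact on $\mathcal M$ and naturally isomorphic to ${\rm id}\oplus\Phi$. Therefore $\Phi_*={\rm id}+\Phi_*$ on $K_i(\mathcal M)$, and $K_i(\mathcal M)=0$.\qed

\begin{thebibliography}{99}
\bibitem{B} L. Bartholdi, {\em Amenability of groups is characterized by Myhill's theorem}, with an appendix by D. Kielak, J. Eur. Math. Soc. 21 (2019); arXiv:1605.09133.
\bibitem{BG} L. Bowen and Y. Gutman, {\em A Juzvinskii addition theorem for finitely generated free group actions}, Ergodic Theory Dynam. Systems 34 (2014).
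\bibitem{E1} G. Elek, {\em The Euler characteristic of discrete groups and Yuzvinskii's entropy addition formula}, Bull. London Math. Soc. 31 (1999).
\bibitem{E2} G. Elek, {\em The rank of finitely generated modules over group algebras}, Proc. Amer. Math. Soc. 131 (2003).
\bibitem{GS} D. Gaboriau and B. Seward, {\em Cost, $\ell^2$-Betti numbers and the sofic entropy of some algebraic actions}, J. Anal. Math. 139 (2019); arXiv:1509.02482.
\bibitem{H} B. Hayes, {\em Fuglede--Kadison determinants and sofic entropy}, Geom. Funct. Anal. 26 (2016).
\bibitem{KL} P. Kropholler and K. Lorensen, {\em Group-graded rings satisfying the strong rank condition}, J. Algebra 539 (2019); arXiv:1901.10001.
\bibitem{La} P.-F. Lam, {\em On expansive transformation groups}, Trans. Amer. Math. Soc. 150 (1970).
\bibitem{Li} H. Li, {\em Compact group automorphisms, addition formulas and Fuglede--Kadison determinants}, Ann. of Math. 176 (2012).
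\bibitem{LL} H. Li and B. Liang, {\em Mean dimension, mean rank, and von Neumann--L\"uck rank}, J. Reine Angew. Math. 739 (2018).
\bibitem{LSW} D. Lind, K. Schmidt and T. Ward, {\em Mahler measure and entropy for commuting automorphisms of compact groups}, Invent. Math. 101 (1990).
\bibitem{L1} W. L\"uck, {\em Dimension theory of arbitrary modules over finite von Neumann algebras and applications to $L^2$-Betti numbers}, arXiv:dg-ga/9707011.
\bibitem{L2} W. L\"uck, {\em $L^2$-invariants from the algebraic point of view}, arXiv:math/0310489.
\bibitem{LR} W. L\"uck and H. Reich, {\em The Baum--Connes and the Farrell--Jones conjectures in $K$- and $L$-theory}, arXiv:math/0402405.
\bibitem{OW} D. Ornstein and B. Weiss, {\em Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. 48 (1987).
\bibitem{Q} D. Quillen, {\em Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.
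\bibitem{Sch} K. Schmidt, {\em Dynamical Systems of Algebraic Origin}, Birkh\"auser, 1995.
\bibitem{Se} B. Seward, {\em Every action of a nonamenable group is the factor of a small action}, J. Mod. Dyn. 8 (2014).
\bibitem{W} C. Weibel, {\em The $K$-book}, Amer. Math. Soc., 2013.
\bibitem{Y} S. A. Yuzvinskii, {\em Metric properties of endomorphisms of compact groups}, Izv. Akad. Nauk SSSR Ser. Mat. 29 (1965).
\end{thebibliography}
\end{document}
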